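\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
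\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[Components of real character varieties]{On the connected components
of real character varieties of punctured Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the connected components of the variety of representations of a
punctured surface group with generic elliptic boundary holonomy. The target is
any adjoint real simple Lie group with a compact Cartan subgroup, and the genus
is any positive integer. Each topological type contains at most one ordinary
component. All other components come from magical $\fsl_2$-triples, and we
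enumerate them. Their number depends on the alcoves containing the boundary
holonomies. For the split group $G_2$ there are always three components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of genus $g$ with $n\ge1$ boundary
circles, and let $G$ be a connected real simple Lie group with trivial centre.
A tuple $c=(c_1,\dots,c_n)$ in $G$ defines the relative character variety
\[
\cR(c)=\Bigl\{(A_j,B_j,C_i)\in G^{2g+n}\ \Big|\
\prod_j[A_j,B_j]\prod_iC_i=1,\ C_i\sim c_i\Bigr\}\Big/G,
\]
where $\sim$ denotes conjugacy. The topological type of the flat bundle is
locally constant on $\cR(c)$, and the basic problem is to find the components
of each type. For $\mathrm{PSL}(2,\R)$ this is known \cite{Go,NS,M}; see also
\cite{KW}. For $\mathrm U(p,q)$ and generic elliptic classes it was solved by
Garc\'ia-Prada, Logares and Mu\~noz \cite{GLM}. The other results in higher
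rank that we know of concern special components: maximal ones \cite{KSZ1,KSZ2},
Hitchin components of orbifolds \cite{ALS}, and compact components in genus
zero, as in \cite{TT}.

Here we solve the problem for generic elliptic classes in every $G$ with a
compact Cartan subgroup. These are exactly the groups in which the elliptic
elements have non-empty interior. We allow any $g\ge1$, and also $g=0$ under
the inequality \eqref{eq:standing}. The components are of two kinds. There is at
most one \emph{ordinary} component of each topological type, and exactly one if
$G$ is not Hermitian (Theorem \ref{thm:ordinary}). The remaining \emph{Cayley}
components are enumerated in Theorems \ref{thm:cayley} and \ref{thm:B}. Each is
labelled by a grading of the Lie algebra, a Weyl conjugate of each $c_i$ which
passes an explicit linear algebra test, and a topological bundle on $\Sigma$.
For instance, for either non-compact real form of $E_8$ the total number of
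components has the shape
\[
2+\sum_x\prod_{i=1}^nN_x(c_i),
\]
where $x$ runs over the gradings and $N_x(c_i)$ counts the conjugates which
pass the test. The local factors are not constant in general, and they can
vanish.

The question is the counterpart for punctured surfaces of a conjecture of
Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{BCGGO}. For closed
surfaces they construct Cayley components from what they call magical
$\fsl_2$-triples. They predict that, apart from these and the maximal ones,
components are determined by their topological type. We do not treat closed
surfaces, and we do not use a Cayley correspondence. We do use their
classification of magical triples.

We follow Hitchin's method \cite{H1,H2}, which reduces the problem to the local
minima of the $L^2$-norm of the Higgs field. The main tool is a bound for the
Euler characteristic of a two-term complex by the ranks of its kernel and
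cokernel. Such bounds were proved for holomorphic triples in \cite{BGG2} and
for chains in \cite[\S4.2]{AGS}. They were applied to minima in \cite{BGG1}
and to irreducibility in \cite{BGGH}. In our setting the punctures improve the
bound, so that it remains strict in genus one. We use it to turn minimality
into a condition on a graded Lie algebra, to show that a general Hodge bundle
has its Higgs field in an open orbit, and to prove the existence of stable
objects. The gradings are classified in Section \ref{sec:gradings}. The
components of the resulting spaces of Hodge bundles are then found by
obstruction theory.

\section{Definitions and basic facts}

In this section we fix the hypotheses and recall the translation into Higgs
bundles.

\subsection{Generic elliptic classes}
From now on $G$ is connected, non-compact and simple, has trivial centre, and
has a compact Cartan subgroup $T$. Let $K\supset T$ be maximal compact. We
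write $\fg=\fk\oplus\fp$ for the \emph{complexified} Cartan decomposition,
$\theta$ for its involution, and $\ft$ for the Lie algebra of $T^\C$. The Lie
algebra $\fg$ is simple, and $\theta$ is conjugation by an element of $T$. The
Weyl groups of $\fg$ and $\fk$ are $W$ and $W_K$.

For a regular $t\in T$ and a root $\alpha$, define $a_\alpha(t)\in(0,1)$ by
$\alpha(t)=\exp(2\pi i\,a_\alpha(t))$. Put
$\varepsilon(t)=\min_\alpha a_\alpha(t)$.

\begin{definition}
A tuple $c\in T^n$ is \emph{generic} if the following hold.
\par i) Each $c_i$ has finite order, and its centralizer in $G^\C$ is $T^\C$.
\par ii) If $\lambda$ generates the character group of a maximal parabolic
subgroup of $G^\C$ containing $T^\C$, then $\prod_i\lambda(w_ic_i)\ne1$ for all
$w_1,\dots,w_n\in W$.
\end{definition}

Generic tuples are dense in $T^n$. For classes of infinite order see
\S\ref{sub:conclusion}. We fix a generic $c$, set
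$\varepsilon_i=\varepsilon(c_i)$ and $\varepsilon=\sum_i\varepsilon_i$, and
assume throughout that
\begin{equation}\label{eq:standing}
2g-2+\varepsilon>0 .
\end{equation}
This is automatic for $g\ge1$. It implies $\kappa:=g-1+\varepsilon>0$.

By ii), no point of $\cR(c)$ factors through a proper parabolic subgroup of
$G^\C$. On the $i$-th boundary circle, its flat bundle is identified with a
fixed model, uniquely up to the connected group $T$. We thus get a $G$-bundle
on $\Sigma$ with prescribed restriction to $\partial\Sigma$. Its isomorphism
class is the \emph{topological type}. The types form a torsor under $\pi_1(G)$.

\subsection{Higgs bundles}
Let $X$ be a compact Riemann surface of genus $g$ with marked points
$D=\{P_1,\dots,P_n\}$. We view $\Sigma$ as the complement of small discs around
$D$. Let $\pi\colon\cX\to X$ be the orbifold whose isotropy group at $P_i$ has
the same order as $c_i$, and let $\omega$ be its canonical bundle. By
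\eqref{eq:standing}, $\cX$ is the quotient of a curve of genus at least two by
a finite group.

A \emph{$G$-Higgs bundle} is a $K^\C$-bundle $E$ on $\cX$, with isotropy
conjugate to $c_i$ at $P_i$, together with
$\phi\in H^0(E(\fp)\otimes\omega)$. It is semistable if the Higgs vector bundle
$(E(\fg),\ad\phi)$ is. By genericity, no reduction of $E(G^\C)$ to a maximal
parabolic subgroup has degree zero. So semistable objects are stable and have
finite automorphism groups. The equivariant non-abelian Hodge correspondence
(\cite{GW}, \cite[Theorem 4.23]{BBG}) gives a homeomorphism between their
moduli space and $\cR(c)$, for the appropriate orientation of the boundary
loops. It preserves topological types, and we identify the two spaces.

Let $z$ be a coordinate on $X$ at $P_i$, and trivialize $E$ in the orbifold
chart so that the isotropy is $t\in W_Kc_i$. For a $T$-stable subspace
$U=\bigoplus U_\alpha$ of $\fg$ put
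\[
U[t]=\bigoplus_\alpha z^{a_\alpha(t)}\,\C\{z\}\,U_\alpha ,\qquad a_0=0 .
\]
This is the module of germs of sections of $E(U)$. The exponents $a_\alpha(t)$
are the \emph{weights} of $E(U)$. If $U\subset\fp$, the germs of sections of
$E(U)\otimes\omega$ are $U[t]\,dz/z$. For a vector bundle $A$ on $\cX$, the
Riemann--Roch formula reads
\begin{equation}\label{eq:RR}
\chi(A)=\deg A+(1-g)\rk A-(\text{sum of all weights of }A).
\end{equation}

\section{Deformations and local minima}

\subsection{Bounds for $\chi$}
Call a vector bundle on $\cX$ \emph{separated} if its weights at $P_i$ lie in
$[\varepsilon_i,1-\varepsilon_i]$ for all $i$. This property passes to
subbundles and duals. It holds for $E(U)$ if $U$ is a sum of root spaces.

\begin{lemma}\label{lem:chi}
Let $(\mathcal E,\Phi)$ be a semistable Higgs vector bundle of slope $\sigma$
on $\cX$, graded by an abelian group so that $\Phi$ is homogeneous. Let
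$C=[A\to B\otimes\omega]$ be one component of $\Phi$, placed in degrees $0,1$.
Let $\cN$ be its kernel, $\mathcal T$ the torsion of its cokernel, and $\cQ$
the cokernel modulo $\mathcal T$.
\par{\rm i)} If $B$ is separated, then $\chi(\cQ)\ge(\sigma+\kappa)\rk\cQ$. If
also $\sigma\ge0$, then $\HH^2(C)=0$.
\par{\rm ii)} If $A$ and $B$ are separated, then
\[
\chi(C)\le\sigma(\rk A-\rk B)-\kappa(\rk\cN+\rk\cQ)-h^0(\mathcal T).
\]
\end{lemma}

\begin{proof}
The subbundle $\cQ^*\otimes\omega\subset B^*$ is killed by the dual Higgs
field, so its slope is at most $-\sigma$. By \eqref{eq:RR},
$\chi(\cQ^*\otimes\omega)\le(-\sigma-\kappa)\rk\cQ$. Serre duality gives the
inequality in i). A non-zero element of $\HH^2(C)^*=H^0(\cQ^*\otimes\omega)$
spans an invariant line subbundle of degree at least $\varepsilon>0$. This is
impossible if $\sigma\ge0$.

Likewise $\chi(\cN)\le(\sigma-\kappa)\rk\cN$. Now ii) follows from
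$\chi(C)=\chi(\cN)-\chi(\cQ)-h^0(\mathcal T)$.
\end{proof}

\subsection{The Hitchin function}\label{sub:morse}
By Lemma \ref{lem:chi}, i), the deformation complex
$E(\fk)\to E(\fp)\otimes\omega$ of a stable Higgs bundle has $\HH^2=0$. Hence
$\cR(c)$ is a K\"ahler orbifold.

Let $x\in\ft$ have real eigenvalues, and denote the eigenspaces of $\ad x$ by
$\fk_j$ and $\fp_j$, $j\in\R$. Put
\[
L=Z_{K^\C}(x),\qquad \fl=\fk_0,\qquad V=\fp_1 .
\]
The connected group $L$ has finitely many orbits on $V$ \cite{V}. We write
$\Omega=L/H$ for the open one. An \emph{$x$-pair} is an $L$-bundle $E$ on
$\cX$, with isotropy $t_i\in W_Kc_i$ at $P_i$, together with
$\phi\in H^0(E(V)\otimes\omega)$. The element $t_i$ is defined up to the Weyl
group $W_L$. The pair is called stable if the induced $G$-Higgs bundle is. It
defines the complexes
\[
C_j=[\,E(\fk_j)\xrightarrow{\ \ad\phi\ }E(\fp_{j+1})\otimes\omega\,].
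\]

We recall the standard properties of the function $\|\phi\|_{L^2}^2$ on
$\cR(c)$ \cite{H1,H2,NS,BGG1}. It is proper and is a moment map for
$\phi\mapsto e^{i\tau}\phi$. So it is a Morse--Bott function with even indices,
and every component of $\cR(c)$ contains exactly one component of the set of
local minima (see \cite{LT} for orbifolds). The critical set is the disjoint
union, over the $W_K$-orbits of $x$, of the moduli spaces of stable $x$-pairs.
The negative space of the Hessian is $\bigoplus_{j>0}\HH^1(C_j)$.

Since automorphism groups are finite, stable $x$-pairs can exist only if
\begin{equation}\label{eq:faithful}
\text{no non-zero central element of $\fl$ acts trivially on $V$.}
\end{equation}

\begin{proposition}\label{prop:min}
A stable $x$-pair is a local minimum if and only if
$\ad\phi\colon\pi_*E(\fk_j)\to\pi_*(E(\fp_{j+1})\otimes\omega)$ is an
isomorphism for all $j>0$.
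\end{proposition}

\begin{proof}
If $\HH^1(C_j)=0$, then $\chi(C_j)\ge0$. Lemma \ref{lem:chi}, ii), with
$\sigma=0$, gives $\cN=\cQ=0$ and $\pi_*\mathcal T=0$. As $\pi_*$ is exact, the
map is an isomorphism. The converse is clear.
\end{proof}

If $\dim\fk_j=\dim\fp_{j+1}$ for all $j>0$, we put
\[
\Delta(e)=\prod_{j>0}\det(\ad e\colon\fk_j\to\fp_{j+1}),\qquad e\in V .
\]
Otherwise we put $\Delta=0$. Away from $D$, the condition in Proposition
\ref{prop:min} says $\Delta(\phi)\neq0$. At the marked points it leads to the
following test.

\begin{definition}\label{def:adm}
For a regular $t\in T$ and root vectors $u_\alpha,u_\beta$, set
$[u_\beta,u_\alpha]_t=[u_\beta,u_\alpha]$ if $a_\alpha(t)+a_\beta(t)<1$, and
$[u_\beta,u_\alpha]_t=0$ otherwise. We call $t$ \emph{$x$-admissible} if there
is $e\in V$ such that $[e,\cdot\,]_t\colon\fk_j\to\fp_{j+1}$ is bijective for
all $j>0$. We write $N_x(c_i)$ for the number of $W_L$-orbits of $x$-admissible
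elements in $W_Kc_i$.
\end{definition}

Reducing modulo $z$, we see that $t$ is admissible exactly when some
$\xi\in V[t]$ induces isomorphisms $\fk_j[t]\to\fp_{j+1}[t]$ for all $j>0$. The
function $N_x$ is locally constant on the regular elements of $T$.

\section{Gradings at a local minimum}\label{sec:gradings}

We now find all $x$ which satisfy \eqref{eq:faithful} and $\Delta\not\equiv0$.
This section is pure Lie theory.

\subsection{Magical triples}\label{sub:magical}
Let $(e,h,f)$ be an $\fsl_2$-triple with $h\in\ft$ and $e,f\in\fp$, and let
$\fz$ be its centralizer. It is \emph{magical} for $\theta$ if $\fz\subset\fk$
and all highest weight vectors of positive weight lie in $\fp$. By
\cite[Theorem C and \S3]{BCGGO}, the list for inner $\theta$ is as follows. We
add the data attached to $x=h/2$, which are read off from the weighted Dynkin
diagrams and the centralizers of the nilpotent orbits \cite{CM}.

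\smallskip
(P) $G$ is split and $e$ is principal. Then $L=T^\C$, $V$ is the sum of the
simple root spaces, and $H=1$. In type $A$ this occurs only for $\fsl_2$.

(T) $G$ is Hermitian of tube type and $h$ is central in $\fk$. Then $V$ is a
simple Jordan algebra and $\fz$ is its algebra of derivations. In the classical
cases the Jordan type of $e$ is $(2,\dots,2)$ or $(3,1,\dots,1)$.

(O) $G$ is locally $\SO(p,q)$, with $3\le p<q$ and $pq$ even, and $e$ has
Jordan type $(2p-1,1^{q-p+1})$. The standard representation is
$\bigoplus_{|j|<p}\C u_j\oplus U'$, where $eu_j=u_{j+1}$. The involution acts
by $(-1)^j$ on $u_j$ and by $(-1)^p$ on $U'$. For odd $p$, $V$ is a sum of
$p-1$ lines. For even $p$, it is the sum of $p-2$ lines and the quadratic space
$\C^{q-p+2}$. The group $H$ is $\SO_{q-p+1}$ for even $q$, and
$\mathrm O_{q-p+1}$ for odd $q$.

(Q) $G$ is the quaternionic form of $F_4$, $E_6$, $E_7$ or $E_8$. The
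involution is $(-1)^j$ on $\fg_j$. The centre of $\fl$ acts on $\fg$ with the
weights of a $G_2$ root system, and
\[
\fg_1=\C\oplus J,\quad \fg_2\cong J,\quad \fg_3\cong J^*,\quad
\fg_4\cong\fg_5\cong\C .
\]
Here $J$ is the simple Jordan algebra of rank three and dimension $6$, $9$,
$15$ or $27$. The group $H$ is $\SO_3$, $\mathrm{PGL}_3$, $\mathrm{PSp}_6$ or
$F_4$, respectively.

\smallskip
In all cases $V$ is a sum of simple Jordan algebras $V_\beta$, and $\Omega$ is
the set where all their norms are non-zero. Moreover
\begin{equation}\label{eq:jordan}
(\fl,V)\cong(\fa_0,\fa_1)\quad\text{for a graded reductive Lie algebra }
\fa=\fa_{-1}\oplus\fa_0\oplus\fa_1 .
\end{equation}
We refer to \cite{FK} for Jordan algebras. Note that \eqref{eq:jordan} also
holds if $x$ is central in $\fk$ and satisfies \eqref{eq:faithful}.

The centre of $\fz$ is zero, except when $G=\SO_0(p,p+1)$, $p\ge2$, and $e$ has
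type $(2p-1,1,1)$. In that case $\fz=\fso(U')=\fso_2$. We then let $x_s$ denote
the sum of $h/2$ and an element of $\fz$ with eigenvalues $\pm s$ on $U'$.

\subsection{Classification}

\begin{theorem}\label{thm:gradings}
Suppose that $x$ satisfies \eqref{eq:faithful} and $\Delta\not\equiv0$, and
that $x$ is not central in $\fk$. Then either $x=h/2$ for a magical triple, or
$G=\SO_0(p,p+1)$ and $x=x_s$. For $x=x_s$ with $s\ge0$ one has $s\le p-2$ and
$s\equiv p\pmod 2$.
\end{theorem}

\begin{proof}
Take $e\in\Omega$. Then $\ad e\colon\fk_j\to\fp_{j+1}$ is bijective for $j>0$
and surjective for $j=0$. As $x$ is not central, $e\ne0$. Complete $e$ to a
triple with $f\in\fp_{-1}$ and, after conjugation by $L$, $h\in\ft$. The
element $y=x-h/2$ lies in $\fz$.

Decompose $\fg$ into \emph{strings}, that is, irreducible $\theta$-stable
$\fsl_2$-modules on which $y$ is a scalar. A string of highest weight $m$ on
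which $y=\eta$ occupies the degrees $\eta-m/2,\dots,\eta+m/2$, and alternates
between $\fk$ and $\fp$. If its top is in $\fk$, injectivity gives
$\eta+m/2\le0$. If its bottom is in $\fp$, surjectivity gives $\eta-m/2<1$.
Applying this also to the dual string under the Killing form $B$, we obtain:
\begin{itemize}
\item[(a)] if $m$ is even and the top is in $\fk$, then $m=\eta=0$;
\item[(b)] if $m$ is even, then $|\eta|<1+m/2$;
\item[(c)] if $m$ is odd, then $\eta\ge m/2$ when the top is in $\fp$, and
$\eta\le-m/2$ when the top is in $\fk$.
\end{itemize}
Let $\fg^{\rm ev}$ be the sum of the strings with $m$ even. Let $\fn^+$ and
$\fn^-$ be the sums of the strings with $m$ odd and top in $\fp$ and in $\fk$,
respectively. These two spaces are isotropic and dual to each other. We show in
three steps that they vanish. Suppose that they do not.

\emph{Step 1: $\fg=\fn^-\oplus\fg^{\rm ev}\oplus\fn^+$ is a grading.} The
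bracket of two strings in $\fn^+$, of highest weights $m$ and $m'$, is a sum of
strings of highest weights $m+m'-2i$, on which $\eta\ge(m+m')/2$. The case
$i=0$ has its top in $\fk$ and is excluded by (a). The cases $i\ge1$ are
excluded by (b). So $\fn^+$ is abelian, and so is $\fn^-$ by the same argument.
For $v\in\fg^{\rm ev}$ and $u,u'\in\fn^\pm$ we get
$B([v,u],u')=B(v,[u,u'])=0$. Hence $[\fg^{\rm ev},\fn^\pm]\subset\fn^\pm$. Let
$\zeta\in\ft$ be the element acting by $\pm1$ on $\fn^\pm$ and by $0$ on
$\fg^{\rm ev}$.

\emph{Step 2: all strings have $m\le2$, and the centre of $\fz$ is $\C\zeta$.}
An element of $\fz\cap\fp$ sends the highest weight vectors of $\fn^+$ to
highest weight vectors in $\fn^+\cap\fk$, hence to zero. So it kills $\fn^\pm$
and vanishes. By (a), the component of $e$ in each simple factor of
$\fg^{\rm ev}$ is therefore zero or magical, for an inner involution.

The pair $([\fg^{\rm ev},\fg^{\rm ev}],\fn^+)$ is one of
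\begin{gather*}
(\fsl_a\oplus\fsl_b,\C^a\otimes\C^b),\quad(\fsl_a,S^2\C^a),\quad
(\fsl_a,\Lambda^2\C^a),\\
(\fso_a,\C^a),\quad(\fso_{10},\C^{16}),\quad(\mathfrak e_6,\C^{27}),
\end{gather*}
and $h$ has odd eigenvalues on $\fn^+$. We compare this with
\S\ref{sub:magical}. In $\fsl_a$ the only Jordan type is $(2,\dots,2)$. This
excludes the second and third pairs, and shows that in the first pair $e$ lies
in one factor. In the fourth pair the type on $\C^a$ must be $(2,\dots,2)$,
since the other magical types have odd blocks. In the fifth the candidates are
$(3,1^7)$ and $(7,1^3)$, and the latter has even eigenvalues on $\C^{16}$. The
sixth is excluded because a magical $h$ has even eigenvalues on
$\mathfrak e_6$, hence on $\C^{27}$, the root lattice having odd index in the
weight lattice.

In the surviving cases $h$ has eigenvalues $\pm1$ on $\fn^\pm$ and $0,\pm2$ on
$\fg^{\rm ev}$, and $\fz$ is the sum of $\C\zeta$ and a semisimple algebra.

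\emph{Step 3.} By Step 2, $x'=(h+\zeta)/2$ acts by $0$ on $\fk$ and by $\pm1$
on $\fp$. By (a), $y$ is central in $\fz$. So $x=x'+r\zeta$, where $r\ge0$ by
(c), and $r\neq0$ because $x$ is not central in $\fk$. Then
$\fn^\pm\subset\fk_{\pm r}\oplus\fp_{\pm(r+1)}$. Hence $\zeta$ kills
$\fl\oplus V$, which contradicts \eqref{eq:faithful}.

Thus $\fg=\fg^{\rm ev}$. By (a), an element of $\fz\cap\fp$ kills all highest
weight vectors of positive weight, and hence all non-trivial strings. These
generate an ideal, so $\fz\cap\fp=0$. Therefore the triple is magical, and $y$
is central in $\fz$. This gives $x=h/2$ or $x=x_s$.

Let $x=x_s$. By \eqref{eq:faithful}, some element of $\fk_0\oplus\fp_1$ links
$U'$ with one of the $u_j$. This forces $s$ to be an integer congruent to $p$
modulo $2$. Finally (b), with $m=2p-2$, gives $s<p$.
\end{proof}

Let $\Xi$ be a set of representatives for the $W_K$-orbits of the elements
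$h/2$, over all magical triples. For $G=\SO_0(p,p+1)$, $p\geq2$, we replace the
non-principal ones by the $x_s$ with $0\le s\le p-2$ and $s\equiv p\pmod2$.

For $x=x_s$ with $s>0$, the grading of the standard representation has
two-dimensional pieces in degrees $\pm s$. So $[\fl,\fl]=\fsl_2$, and $V$ is
the sum of $p-3$ lines, $\C^2$ and $(\C^2)^*$. In this case the \emph{norms}
are the coordinates on the lines and the pairing of the last two summands.
Again $\Omega$ is the set where all norms are non-zero.

\subsection{The zeros of $\Delta$}

\begin{proposition}\label{prop:Delta}
Let $x\in\Xi$ be non-central in $\fk$. Then $\{\Delta\ne0\}=\Omega$, unless $x$
is principal of type $B_p$, $p\ge2$. In that case $\Delta$ is a monomial
involving exactly the simple roots other than the first one, $e_1-e_2$.
\end{proposition}

\begin{proof}
The strings show that $\Delta\ne0$ on $\Omega$. So $\Delta$ is a product of
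powers of the norms, and we must see which ones occur.

In case (P), let $e'$ be the sum of the simple root vectors other than
$u_\beta$, and suppose that $\Delta(e')\ne0$. The element $e'$ is principal in
a maximal Levi subalgebra. Let $\fn_1\oplus\fn_2\oplus\cdots$ be the
corresponding nilradical. Each string of $e'$ in it has its top in $\fp$, and
only the string starting at $u_\beta$ has its bottom in $\fp$. So this is the
only string of odd dimension.

The dimensions of the strings in the irreducible module $\fn_1$ all have the
same parity. Hence $\fn_1$ is a single string of odd dimension, and the
quotient $\fn_2$ of $\Lambda^2\fn_1$ is zero. By the list in Step 2 above,
outside type $A$ this happens only for the first simple root of $B_p$. For that
root the strings show that indeed $\Delta(e')\neq0$.

In case (O), and for $x_s$, restrict $\Delta$ to the simple root spaces of
$\fso_{2p-1}$. By case (P), the result involves all simple roots but possibly
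the first. That one occurs through the map
$u_{p-2}\wedge u\mapsto u_{p-1}\wedge u$, where $u\in U'$ has degree $\ge0$. So
every norm occurs.

In case (Q), the map $\fg_2\to\fg_3$ depends only on the component of $e$ in
$J$, and $\fg_4\to\fg_5$ only on the component in $\C$. So both norms occur.
\end{proof}

\section{Spaces of pairs}

In this section $x$ belongs to $\Xi$, or is central in $\fk$ and satisfies
\eqref{eq:faithful}. We fix $t=(t_1,\dots,t_n)$ with $t_i\in W_Kc_i$. Let
$\cF=\cF_x(t)$ be the algebraic stack of $x$-pairs with isotropy $t$, stable or
not, whose Higgs field lies in $\Omega$ at the generic point of $X$.

\subsection{General pairs}\label{sub:general}
Let $I_i$ be the group of germs of automorphisms of the $L$-bundle at $P_i$. It
is connected, because $t_i$ has centralizer $T^\C$. Its Lie algebra is
$\fl[t_i]$.

\begin{lemma}\label{lem:germ}
There is $\xi_i\in V[t_i]$ with $[\fl[t_i],\xi_i]=V[t_i]$.
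\end{lemma}

\begin{proof}
Assume first \eqref{eq:jordan}. We adapt Harish-Chandra's construction of
strongly orthogonal roots, by induction on $\dim V$. Choose a weight $\beta$ of
$V$ with $a_\beta=a_\beta(t_i)$ minimal, and complete $u_\beta$ to an
$\fsl_2$-triple in $\fa$. As $V$ is abelian, the coroot of $\beta$ has
eigenvalues $\ge0$ on $V$. Its kernel $V'$ is the degree one part of the
centralizer $\fa'$ of the triple. Let $\xi'\in V'[t_i]$ solve the problem for
$\fa'$, and put $\xi_i=z^{a_\beta}u_\beta+\xi'$.

The image of $\ad\xi_i$ contains $V'[t_i]$. Let $u_\gamma\in V$ have eigenvalue
$r>0$, and write $u_\gamma=[v,u_\beta]$ with $v\in\fl$ of weight
$\gamma-\beta$. Then $z^{a_\gamma-a_\beta}v\in\fl[t_i]$, by minimality of
$a_\beta$. Its bracket with $\xi_i$ is $z^{a_\gamma}u_\gamma$ plus a term of
eigenvalue $r-2$. Induction on $r$ gives surjectivity.

There remains $x_s$ with $s>0$. Let $\xi_i=\sum z^{a_\gamma}u_\gamma$, the sum
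being over all weights of $V$ except the weight of $\C^2$ with the larger
exponent. These weights are linearly independent, so $\ft[t_i]$ produces the
corresponding summands of $V[t_i]$. A root vector of $\fsl_2$ produces the last
summand.
\end{proof}

In bases of the free modules $\fl[t_i]$ and $V[t_i]$, the expression
$\exp(u)\xi_i$ is a holomorphic function of $z$ and of the coordinates of $u$.
By the implicit function theorem, the orbit $I_i\xi_i$ is the preimage of a
dense open subset of $V[t_i]/zV[t_i]$. For the same reason, a family of germs
in this orbit is locally trivial. We call these germs \emph{general}.

\begin{proposition}\label{prop:general}
{\rm i)} The stack $\cF$ is smooth. For any finite set $S\subset X$, the map
which assigns to a pair with a trivialization along $S$ the jet of $\phi$ along
$S$, of any fixed order, is smooth.
\par{\rm ii)} The components of the moduli space of stable $x$-pairs with
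isotropy $t$ correspond bijectively to the components of $\cF$ which contain a
stable pair.
\end{proposition}

\begin{proof}
i) The obstructions lie in $\HH^2(C_0\otimes\pi^*\mathcal O(-NS))$, $N\ge0$.
These groups vanish, because the cokernel of $C_0$ is torsion.

ii) The stack of stable $x$-pairs is smooth by Lemma \ref{lem:chi}, i). Let
$(E,\phi)$ be a general point of one of its components, and let $\cQ$ be the
cokernel of $C_0$ modulo torsion. The orbit of the generic value of $\phi$ is
constant near this point. So the map $\HH^1(C_0)\to H^0(\cQ)$ is zero. On a
curve this map is surjective, and $h^0(\cQ)\ge\kappa\rk\cQ$. Hence $\cQ=0$,
that is, $(E,\phi)\in\cF$. The claim follows, as components of smooth stacks
are irreducible and stability is open.
\end{proof}

In particular, a general member of any component of $\cF$ has general germs at
$D$. We denote by $\cF^0\subset\cF$ the open substack where the germs at $D$
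are general and $\phi$ takes values in $\Omega$ everywhere on $X\setminus D$.

\subsection{Reduction to topology}\label{sub:topology}
A \emph{smooth pair} consists of a smooth $L$-bundle $E$ on $\cX$, a smooth
section $\phi$ of $E(V)\otimes\omega$, a finite set $S\supset D$, and a
holomorphic structure on $E$ near $S$. We require $\phi$ to be holomorphic near
$S$ and to take values in $\Omega$ outside $S$. The next lemma is in the spirit
of \cite{AB}.

\begin{lemma}\label{lem:h}
If two points of $\cF$ are joined by a path of smooth pairs, along which $S$
may move, then they lie in the same component of $\cF$.
\end{lemma}

\begin{proof}
Consider the $\bar\partial$-operators on $E$ which extend the given one near
$S$ and satisfy $\bar\partial\phi=0$. They form a convex set. It is non-empty,
because $\ad\phi\colon E(\fl)\to E(V)\otimes\omega$ is surjective outside $S$.
A partition of unity then gives a continuous choice along the path, with
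prescribed values at the ends.
\end{proof}

Trivialize $\omega$ smoothly over $\Sigma$. A section with values in
$\Omega=L/H$ is then a reduction to $H$. So $\xi_i$ defines an $H$-bundle on
the $i$-th boundary circle. The stabilizer $A_i\subset I_i$ of $\xi_i$ acts on
this bundle, the action being well defined up to homotopy.

\begin{definition}\label{def:B}
Consider the isomorphism classes of topological $H$-bundles on $\Sigma$ which
are identified with these models on $\partial\Sigma$. We let $\cB_x(t)$ be the
quotient of this set by $\prod_i\pi_0(A_i)$.
\end{definition}

The set $\cB_x(t)$ is finite if $\pi_1(H)$ is finite.

\begin{proposition}\label{prop:B}
{\rm i)} There is a natural bijection $\pi_0(\cF^0)\cong\cB_x(t)$.
\par{\rm ii)} If $H$ is connected and $\pi_2(\Omega)=0$, then $\cB_x(t)$ is a
torsor under $\pi_1(H)$. Its elements are distinguished by the topological type
of the $L$-bundle.
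\end{proposition}

\begin{proof}
i) A pair in $\cF^0$ is identified with $\xi_i$ near $P_i$, uniquely up to
$A_i$, and this can be done locally in families. So we get a map
$\pi_0(\cF^0)\to\cB_x(t)$. It is injective by Lemma \ref{lem:h}, and surjective
by the proof of that lemma.

ii) The $H$-bundles with the given boundary form a torsor under $\pi_1(H)$.
This group injects into $\pi_1(L)$, since $\pi_2(L/H)=0$. So these bundles
inject into the $L$-bundles with the given boundary. On the latter $A_i$ acts
trivially, because $I_i$ is connected.
\end{proof}

If $V$ is a simple Jordan algebra, the norm makes $\Omega$ a bundle over
$\C^*$. Its fibre is a point, an affine quadric of dimension at least two, or
one of $\SL_r/\SO_r$, $\SL_r$, $\SL_{2r}/\Sp_{2r}$, $E_6/F_4$. Therefore
\begin{equation}\label{eq:homotopy}
\pi_1(\Omega)=\Z,\qquad \pi_2(\Omega)=0\ \text{ unless }V=S^2\C^r,\ r\ge2 .
\end{equation}

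\subsection{Existence of stable pairs}

\begin{proposition}\label{prop:stable}
{\rm i)} If $G$ is not Hermitian and $x=0$, every component of $\cF$ contains a
stable pair.
\par{\rm ii)} If $G$ is not $\SO_0(p,p+1)$ with $p\ge2$, and $x\in\Xi$, every
component of $\cF^0$ contains a stable pair.
\end{proposition}

\begin{proof}
Suppose that a component consists of unstable pairs.

\emph{Step 1: the Harder--Narasimhan reduction.} The canonical reduction of the
associated $G^\C$-Higgs bundle \cite{DP} is unique and does not change when
$\phi$ is rescaled. So it descends from a Galois cover to $\cX$, and is
compatible with $\theta$ and with the grading. It is thus described by a
non-zero $y\in\ft$ with real eigenvalues, whose eigenspaces we denote by upper
indices. The bundle $E$ reduces to the parabolic subgroup with Lie algebra
$\fl^{\ge0}$, and $\phi$ takes values in $V^{\ge0}$. For the graded pair
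$(E_0,\phi_0)$, each $(E_0(\fg^\sigma),\ad\phi_0)$ is semistable of slope
$\sigma$. The complex $C=C_0$ is filtered, with quotients
\[
C^\sigma=[\,E_0(\fl^\sigma)\to E_0(V^\sigma)\otimes\omega\,].
\]

Pairs with such a reduction form countably many families of finite type, and
one of them dominates our component. By generic smoothness there is a point
where $\HH^1(C^{\ge0})\to\HH^1(C)$ is surjective. Lemma \ref{lem:chi}, i),
gives $\HH^2(C^{\ge0})=0$. So $\HH^1(C/C^{\ge0})=0$, and Lemma \ref{lem:chi},
ii), yields
\[
0\le\sum_{\sigma<0}\chi(C^\sigma)\le
\sum_{\sigma<0}\sigma d_\sigma-
\kappa\sum_{\sigma<0}(\rk\cN^\sigma+\rk\cQ^\sigma),
\]
where $d_\sigma=\dim\fl^\sigma-\dim V^\sigma$. At the generic point $\ad\phi$
is a filtered surjection $\fl\to V$. Hence $\sum_{\sigma\le-r}d_\sigma\ge0$ for
all $r>0$. Integration over $r$ gives $\sum_{\sigma<0}\sigma d_\sigma\le0$. So
all $\cN^\sigma$ and $\cQ^\sigma$ vanish. In other words, the generic value
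$e_0\in V^0$ of $\phi_0$ gives bijections
\begin{equation}\label{eq:bij}
\ad e_0\colon\fl^\sigma\to V^\sigma\qquad(\sigma<0).
\end{equation}

\emph{Step 2: $y$ is central in $\fl$.} We may work in one simple factor of the
algebra in \eqref{eq:jordan}, which we again call $\fa$. If $e_0=0$ there, the
claim is clear from \eqref{eq:bij}. This already proves i), since $\fk$ is then
semisimple.

If $e_0$ is invertible, then $y$ lies in the stabilizer of $e_0$ and has no
negative eigenvalues on it. By our assumption on $G$ this stabilizer is
semisimple, so $y=0$ in this factor.

Otherwise complete $e_0$ to a triple $(e_0,h_0,f_0)$ commuting with $y$. Let
$\bar x$ be the grading element of $\fa$. Then $2\bar x-h_0$ defines the Peirce
grading $\fa=\bigoplus_{|i|\le2}\fa^{(i)}$. Here $\fa^{(2)}$ consists of the
trivial strings in $\fa_1$. The space $\fa^{(-1)}\ne0$ consists of the
two-dimensional strings with top in $\fa_0$. By \eqref{eq:bij}, $y\ge0$ on
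both, and hence $y\le0$ on $\fa^{(1)}$.

The spaces $\fa^{(\pm1)}$ generate the simple algebra $\fa$. So
$\fa^{(2)}=[\fa^{(1)},\fa^{(1)}]$, and $y=0$ on $\fa^{(2)}$. The element
$2\bar x-h_0$ is the neutral element of a triple, given by the complementary
idempotent $e_1\in\fa^{(2)}$. Thus $\ad e_1\colon\fa^{(-1)}\to\fa^{(1)}$ is an
isomorphism commuting with $y$. So $y$ vanishes on $\fa^{(\pm1)}$, and hence on
$\fa$.

\emph{Step 3: degrees.} Let $\gamma_\beta$ be the character by which the centre
of $\fl$ acts on $V_\beta$. All components of $\phi$ are non-zero, so
$\gamma_\beta(y)\ge0$. By \eqref{eq:faithful}, the simple roots of $\fl$ and the
lowest weights of the $V_\beta$ form a base of the semisimple algebra
$\bigoplus_{j\in\Z}(\fk_{2j}\oplus\fp_{2j+1})$. The element $y$ is dominant for
this base. Hence the character $B(y,\cdot)$ of $\fl$ is
$\sum n_\beta\gamma_\beta$ with $n_\beta\ge0$. Evaluating its degree on $E$, we
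get
\[
\sum_\beta n_\beta\,\mu(E(V_\beta))=\sum_\sigma\sigma\deg E(\fg^\sigma)
=\sum_\sigma\sigma^2\dim\fg^\sigma>0 ,
\]
where $\mu$ is the slope.

On the other hand, let the norm of $V_\beta$ have degree $r$. Evaluated on
$\phi$, it is a section of a line bundle of degree
$r(\mu(E(V_\beta))+2g-2+n)$, without zeros outside $D$. The germ
$\sum\lambda_\gamma z^{a_\gamma}u_\gamma$ is general for general
$\lambda_\gamma$, and no monomials of the norm cancel on it. So the order of
the section in $z$ at $P_i$ is at most $r(1-\varepsilon_i)$. This gives
\begin{equation}\label{eq:slope}
\mu(E(V_\beta))\le-(2g-2+\varepsilon)<0,
\end{equation}
which is a contradiction.
\end{proof}

\section{Counting components}

By \S\ref{sub:morse}, the local minima in a component of $\cR(c)$ form one
component of a moduli space of stable $x$-pairs.

\begin{definition}
A component of $\cR(c)$ is a \emph{Cayley component} if $x$ is not central in
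$\fk$, or if $G$ is of tube type and the general minimum lies in $\cF^0$.
Otherwise it is \emph{ordinary}.
\end{definition}

If $G$ is not Hermitian, a component is thus ordinary exactly when it contains
a representation with values in $K$.

\subsection{Ordinary components}

\begin{theorem}\label{thm:ordinary}
Each topological type contains at most one ordinary component. If $G$ is not
Hermitian, it contains exactly one.
\end{theorem}

\begin{proof}
Here $x$ is central in $\fk$. So $L=K^\C$, and every stable $x$-pair is a local
minimum. If $G$ is not Hermitian, then $x=0$ and $\cF$ is the stack of
$K^\C$-bundles. It has one component of each type, and Proposition
\ref{prop:stable}, i), applies.

Let $G$ be Hermitian. By \eqref{eq:faithful} there are two choices $\pm x$,
with $\fp=\fp_1\oplus\fp_{-1}$. The subbundle $E(\fp_1)$ is killed by
$\ad\phi$, so it has negative degree by stability. Thus the topological type
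determines $x$. By Proposition \ref{prop:general}, ii), it is enough to connect
in $\cF$ any two general pairs of the given type.

If $G$ is not of tube type, then $V$ has no non-constant relative invariant,
and $V\setminus\Omega$ has codimension at least two. By Proposition
\ref{prop:general}, i), a general pair lies in $\cF^0$. As $\Omega$ is
$2$-connected, any two sections over $\Sigma$ with the same boundary values are
homotopic relative to the boundary. We conclude by Lemma \ref{lem:h}.

Let $G$ be of tube type. By Proposition \ref{prop:general}, i), the norm of a
general $\phi$ has only simple zeros $y_1,\dots,y_m$ outside $D$. The type
determines $m$, and $m\ge1$ for an ordinary component. We use two kinds of
paths of smooth pairs. We may move the points $y_j$ by an isotopy. We may also
move the germ at $y_j$ along a path of germs whose norm has a simple zero,
interpolating in a collar.

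Such germs form a connected family, since the norm is irreducible. So we may
assume that our two pairs have the same smooth bundle, and that they agree on
discs around $D$ and the $y_j$. Let $\Sigma'$ be the complement of these discs.
We have two sections $\phi,\phi'$ of an $\Omega$-bundle over $\Sigma'$, which
agree on the boundary.

By \eqref{eq:homotopy}, the first obstruction to a homotopy is the class of the
ratio of their norms in $H^1(\Sigma',\partial\Sigma';\Z)\cong H_1(\Sigma')$.
Take a loop of germs at $y_1$ along which the leading coefficient of the norm
turns once. It changes the class by the boundary circle around $y_1$, up to
sign. Moving $y_1$ around a loop $\gamma$ changes the class by $\pm\gamma$
modulo that circle. These elements generate $H_1(\Sigma')$, so we can make the
first obstruction vanish.

The second obstruction lies in $H^2(\Sigma',\partial\Sigma';\pi_2(\Omega))$.
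This group is zero unless $V=S^2\C^r$ with $r\ge2$. In that case
$\Omega=\mathrm{GL}_r/\mathrm O_r$. We have $\pi_2(\Omega)=\Z/2$ for $r\ge3$.
For $r=2$ we have $\pi_2(\Omega)=\Z$, and the loop around $y_1$ acts by $-1$.
In both cases the obstruction group is $\Z/2$, and it is detected by the class
$w_2$ of the tautological $\mathrm O_r$-bundle.

We may assume that the germ at $y_1$ is $\diag(z,1,\dots,1)$. Move it along the
loop
\[
\diag(ze^{i\tau},e^{-i\tau},1,\dots,1),\qquad0\le\tau\le2\pi .
\]
This does not change the norm. On the torus with coordinates $\arg z$ and
$\tau$, and corresponding classes $u,v\in H^1(\,\cdot\,;\Z/2)$, the
tautological bundle has $w_2=(u+v)v\ne0$. So this move changes the second
obstruction, and we can make it vanish as well. Lemma \ref{lem:h} completes the
proof.
\end{proof}

\subsection{Cayley components}
We call $t=(t_1,\dots,t_n)$ \emph{admissible} if each $t_i\in W_Kc_i$ is
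$x$-admissible. Such tuples are counted modulo $W_L^n$, so there are
$\prod_iN_x(c_i)$ of them.

\begin{theorem}\label{thm:cayley}
Suppose that $G$ is not $\SO_0(p,p+1)$ with $p\ge2$. Then the Cayley components
of $\cR(c)$ are in bijection with the finite set
\[
\bigsqcup_{x\in\Xi}\ \bigsqcup_{t\ \mathrm{admissible}}\cB_x(t).
\]
In particular, there are none unless $G$ appears in the list of
\S\ref{sub:magical}.
\end{theorem}

\begin{proof}
The grading of a Cayley component lies in $\Xi$, by Proposition \ref{prop:min}
and Theorem \ref{thm:gradings}. Let $x\in\Xi$ be non-central, and consider a
stable $x$-pair with general germs at $D$. By Propositions \ref{prop:min} and
\ref{prop:Delta}, and the remark after Definition \ref{def:adm}, it is a local
minimum exactly when it lies in $\cF^0$ and $t$ is admissible. For central $x$,
admissibility is an empty condition, and $\cF^0$ enters by definition.

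By Proposition \ref{prop:general}, the Cayley components therefore correspond
to the components of the stacks $\cF^0$, for admissible $t$, which contain a
stable pair. All of them do, by Proposition \ref{prop:stable}. They are listed
by Proposition \ref{prop:B}.
\end{proof}

Using Proposition \ref{prop:B}, ii), together with \eqref{eq:homotopy} and
Theorem \ref{thm:ordinary}, we obtain closed formulas. Each group below stands
for the adjoint group locally isomorphic to it.

\begin{corollary}\label{cor:count}
{\rm i)} For $\mathrm{SU}(p,q)$, $\SO^*(2r)$, $\SO(2,2r)$, $E_{6(-14)}$ and
$E_{7(-25)}$, each topological type is empty or connected.
\par{\rm ii)} For $\Sp(p,q)$, $\SO(2r,1)$ with $r\ge2$, and $F_{4(-20)}$, there
are $|\pi_1(G)|$ components.
\par{\rm iii)} The number of components is
\[
|\pi_1(G)|+b\sum_{x\in\Xi}\prod_{i=1}^nN_x(c_i)
\]
for the following groups:
\[
\begin{array}{l|c}
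G&b\\ \hline
G_{2(2)},\ E_{7(7)},\ E_{8(8)},\ E_{8(-24)},\ \SO(2r,2r)\text{ with }r\ge2&1\\
E_{7(-5)},\ \SO(p,q)\text{ with }3\le p\le q-2\text{ and $q$ even}&2\\
E_{6(2)}&3
\end{array}
\]
\end{corollary}

\begin{proof}
For the tube type groups in i), $H$ is $\mathrm{PGL}_p$, a projective
symplectic group, $\SO_{2r-1}$ or $F_4$, and $\pi_2(\Omega)=0$. So a type with
$m=0$ contains at most one Cayley component and no ordinary one. A type with
$m>0$ contains no Cayley component. For the other groups in i), and for those
in ii), $\Xi$ is empty. In iii), $H$ is connected, $\pi_2(\Omega)=0$, and
$b=|\pi_1(H)|$.
\end{proof}

\subsection{The groups $\SO_0(p,p+1)$}
Here stability is not automatic, as for closed surfaces \cite{Co,ABCGGO}. We
write $U=\bigoplus U_j$ for the graded orthogonal bundle associated with an
$x$-pair. An unstable pair has a graded, invariant, isotropic subbundle
$F\subset U$ of positive degree.

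For $x=x_s$ and a pair in $\cF^0$, at most two isotropic line subbundles of
$U_s$ or $U_{-s}$ are killed by $\phi$. They are determined by the reduction to
$H$, so their degrees depend only on the class in $\cB_x(t)$. Let $\cB_x^-(t)$
be the set of classes for which all such subbundles have negative degree.

\begin{theorem}\label{thm:B}
Let $G=\SO_0(p,p+1)$, $p\ge2$. The Cayley components are the following, where
$x\in\Xi$ and $t$ is admissible.
\par{\rm i)} For principal $x$, there is one component for each integer $m$
with
\[
0\le m<p(2g-2+n)-\sum_{i=1}^n\ \sum_{\beta\ \mathrm{simple}}a_\beta(t_i).
\]
\par{\rm ii)} For $x=x_s$, there is one component for each element of
$\cB^-_x(t)$.
\end{theorem}

\begin{proof}
i) We use Propositions \ref{prop:min} and \ref{prop:Delta}. At a minimum, $t$
is admissible and the maps $U_j\to U_{j+1}\otimes\omega$, $0\le j\le p-2$, have
only the zeros forced by the weights. The map $U_{p-1}\to U_p\otimes\omega$ is
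non-zero by stability, and has an arbitrary further divisor of some degree
$m\ge0$ on $X$. This divisor determines the pair, so these pairs form the
connected variety $\mathrm{Sym}^mX$.

As in \eqref{eq:slope}, $0=\deg U_0>\deg U_1>\dots>\deg U_{p-1}$. The possible
subbundles $F$ are $U_j\oplus\dots\oplus U_p$, $j\ge1$. So stability means
$\deg U_p<0$. The weight of $U_p$ is the sum of the simple roots, which gives
the stated inequality.

ii) The proof of Theorem \ref{thm:cayley} applies, once we show that a pair in
$\cF^0$ is stable exactly when its class lies in $\cB_x^-(t)$. Necessity is
clear.

For the converse, the argument for \eqref{eq:slope} applies to each norm. It
gives $\deg U_j<0$ for $1\le j\le p-1$, $j\ne s$. Let
$a\colon U_{s-1}\to U_s\otimes\omega$ and $b\colon U_s\to U_{s+1}\otimes\omega$
be the components of $\phi$. The map $U_{s-1}\to(U_s/\ker b)\otimes\omega$ has
no zeros outside $D$. At $P_i$ its order in $z$, with respect to $dz/z$, is
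$\ord(ba)-\ord(b)\le1-\varepsilon_i$. Hence
\begin{equation}\label{eq:last}
\deg(U_s/\ker b)<\deg U_{s-1}.
\end{equation}

Let $F=\bigoplus F_j$ be invariant and isotropic. At the generic point it does
not contain the middle vector $u_0$ of the long Jordan block. So $F_j=0$ for
$j<0$, except that for $s>0$ the piece $F_{-s}$ may be the line killed by
$\phi$. That line has negative degree by hypothesis.

If $s>0$, then $F_0=0$. Both $\ker b$ and $U_s/\ker b$ have negative degree, so
every non-zero subbundle of $U_s$ does. If $s=0$, then $F_0$ is zero or an
isotropic line. If this line is not killed by $\phi$, then $F_1=U_1$, and
\eqref{eq:last} gives $\deg F_0+\deg F_1<0$. In all cases a non-zero $F$ has
negative degree.
\end{proof}

\subsection{Examples}
For a root $\alpha$ and $t=\exp(2\pi i\lambda)$, write
$[\alpha]=\sin\pi\alpha(\lambda)$. Then $a_\alpha(t)+a_\beta(t)<1$ if and only
if $[\alpha][\beta][\alpha+\beta]>0$.

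\begin{example}
Let $G$ be the split group $G_2$, with short simple root $\alpha$ and long
simple root $\beta$. The set $\Xi$ has one element. Admissibility concerns the
maps from height $2$ to height $3$ and from height $4$ to height $5$. It reads
\[
[\alpha][\alpha+\beta][2\alpha+\beta]>0,\qquad
[\beta][3\alpha+\beta][3\alpha+2\beta]>0 .
\]
These are the products over the positive short roots and over the positive long
roots. The group $W_K$ has order four. It is generated by a short reflection,
which changes the first sign only, and a long reflection, which changes the
second only. So $N_x\equiv1$. As $\pi_1(G)=\Z/2$, the variety $\cR(c)$ always
has exactly three components.
\end{example}

\begin{example}
Let $G=\mathrm{PSp}(6,\R)$. There are two principal gradings $\pm x$, and each
admissible tuple gives one component. For the simple roots $e_1-e_2$,
$e_2-e_3$, $2e_3$, the map from height $2$ to height $3$ is triangular.
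Admissibility means that the three numbers
\[
[e_1-e_3][2e_3][e_1+e_3],\quad[e_2+e_3][e_2-e_3][2e_2],\quad
[e_1+e_2][e_1-e_2][2e_1]
\]
are positive. The group $W_K$ permutes $e_1,-e_2,e_3$.

Lift $c_i$ to $\mathrm U(3)$, and order its eigenvalues
$\lambda_1,\lambda_2,\lambda_3$ by decreasing real part. Checking the six
permutations gives
\[
N_x(c_i)=\begin{cases}0&\text{if }
\operatorname{Im}\lambda_1<0<\operatorname{Im}\lambda_3,\\
1&\text{otherwise,}\end{cases}
\qquad N_{-x}(c_i)=N_x(c_i^{-1}).
\]
So there are two components of principal type, or one, or (for $n\ge2$) none,
depending on the boundary classes.
\end{example}

\subsection{Concluding remarks}\label{sub:conclusion}
i) Finite order was assumed in order to work on an orbifold. The spaces of
representations form a semi-algebraic family over $T^n$. By Hardt's triviality
theorem \cite{Ha}, their number of components is locally constant on a dense
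open semi-algebraic subset. Generic tuples are dense, and $N_x$ is locally
constant on regular elements. So the numbers in Corollary \ref{cor:count} are
valid for all $c\in T^n$ which satisfy \eqref{eq:standing} and lie outside a
proper real algebraic subset, whatever their order.

ii) For Hermitian $G$, Theorem \ref{thm:ordinary} does not say which types
contain an ordinary component. That is the separate question of the sharp
Milnor--Wood inequality for the given classes. We have also left aside
non-generic and non-elliptic classes, and spheres for which
\eqref{eq:standing} fails.

\end{document}
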